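\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\sa}{\mathsf a}
\renewcommand{\sb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\RAF}{\boldsymbol\Omega^1_{\alpha\text{-ax}}}
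\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{The optimal regularity of the 2D Yang--Mills measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best modulus of continuity that a gauge-fixed representative of the two-dimensional Yang--Mills measure can have. For every compact surface and every compact connected structure group, there is a representative whose integral along a segment of length $r$ is $O(r\log^{3/4}(1/r))$, uniformly in the segment. On each principal bundle the random constant has Gaussian tails. No representative has a better modulus. The exponent $3/4$ is that of the Leighton--Shor matching theorem, and it is smaller than the exponent of the Gaussian free field. The same construction proves the rough Uhlenbeck compactness theorem of Chevyrev, Klose and Mohamed for all $\alpha\in(\frac13,\frac12)$, with the optimal output regularity $2\alpha$.
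\end{abstract}

\tableofcontents

\section{Introduction}

Let $G\subset \mathrm U(N)$ be a non-trivial compact connected Lie group, and fix an $\Ad$-invariant inner product on its Lie algebra $\fg$. On a surface with an area measure, the Yang--Mills (YM) measure is the heuristic law
\[
\exp\big(-\tfrac12\|F^A\|_{L^2}^2\big)\,dA
\]
of a connection $A$ with curvature $F^A$. The exponent is unchanged by the gauge transformations $A\mapsto A^g=gAg^{-1}-(dg)g^{-1}$. The measure therefore prescribes only the gauge orbit of $A$, and it has been constructed rigorously as a law of random holonomies \cite{Dri,GKS,Sen,Lev03,Lev10}. One is free to choose a point in each orbit, and this choice affects regularity. We study the following problem, posed as Question~1 by Chevyrev, Klose and Mohamed \cite{CKM}.

\begin{question}
How regular can a random connection be if its gauge orbit has the YM law?
\end{question}

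\paragraph{Prior work.}
The axial gauge gives H\"older--Besov regularity just below $-\frac12$. On the torus, for simply connected $G$, Chevyrev \cite{Che} found a representative of regularity just below $0$, with bounds on its integrals along axis-parallel lines. Chevyrev and Shen \cite{CS} showed that on the torus one may take a Gaussian free field (GFF) plus an almost Lipschitz remainder. A quantitative form of Uhlenbeck's theorem \cite{Uhl} is used in the recent construction of the Yang--Mills--Higgs measure on the torus \cite[Sec.~13.6]{BCHZ}. On general surfaces, representatives have been built in a Morse gauge \cite{DN,CDGRT}. Their regularity is no better than that of the axial gauge.

The closest work is \cite{CKM}, which treats the unit square using regularity structures. Its main theorem takes a rough connection in the axial gauge, of regularity $\alpha\in(\frac49,\frac12)$, to a gauge equivalent element of the space $\Omega^1_\beta$ of \cite{CCHS}, for $\beta<6\alpha-2$. It follows there that, for each $\beta<1$, the YM measure has a representative in $\Omega^1_\beta$ whose norm is at most of order $p^{(2+\beta)/2+\delta}$ in $L^p$. The extension to other surfaces is left open.

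\paragraph{Summary of contributions.}
\begin{itemize}
\item \textbf{Rough Uhlenbeck compactness.} We prove it for all $\alpha\in(\frac13,\frac12)$ with $\beta=2\alpha$, which is optimal. The existence of the gauge needs only a bound on holonomies around triangles.
\item \textbf{Gauge-fixed YM measure.} On any compact surface we construct a single representative that lies in every $\Omega^1_\beta$, $\beta<1$. Its line integrals have modulus $r\log^{3/4}(1/r)$, and on each bundle its norm is of order $\sqrt p$ in $L^p$.
\item \textbf{Optimality.} No representative has a better modulus.
\end{itemize}
The GFF is usually taken as the benchmark in this problem. Its averages at scale $r$ reach order $\log(1/r)$ at thick points \cite{HMP}, while those of our representative are $O(\log^{3/4}(1/r))$. The best gauge is thus strictly more regular than the GFF.

\paragraph{Comparison with prior works.}
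Our gauge is built one scale at a time, by spreading holonomy evenly along edges and interpolating inside squares. This scheme, and the use of simple connectedness at coarse scales, come from \cite{Che}. We add three things to it. First, we run it in a general Banach algebra, which yields the Lipschitz estimates. Second, we let the coarse scale depend on the position, which yields the Gaussian tails. Third, inside each square we use a flow of least supremum norm. The size of this flow is given by the theorem of Leighton and Shor \cite{LS}, in the Gaussian form found in \cite{Tal,DW}. That a nonlinear choice can beat the Coulomb gauge at critical regularity is familiar from the work of Bourgain and Brezis \cite{BB} on the divergence equation.

\paragraph{Open problems.}
We do not identify the best constant in front of $r\log^{3/4}(1/r)$. For the underlying scalar isoperimetric problem, the existence of such a constant was recently proved in \cite{COP}. We do not claim that the gauge of Theorem~\ref{thm:YM} is continuous in the data, and we do not know whether the power of $R$ in Theorem~\ref{thm:RUC} is optimal.

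\subsection{Main results, strategy, and outline}

Let $\Lambda=[0,1]^2$. An \emph{additive function} is a map $B\colon\Lambda^2\to\fg$ such that $B(x,y)+B(y,z)=B(x,z)$ for collinear $x,y,z$. The basic example is the integral of a $1$-form from $x$ to $y$. For a triangle $T=(x,y,z)$ of area $|T|$, put $B(\partial T)=B(x,y)+B(y,z)+B(z,x)$. Given two moduli $\omega,\theta$, set
\[
|B|_{\omega,\theta}=\sup_{x\ne y}\frac{\|B(x,y)\|}{\omega(|x-y|)}+\sup_{|T|>0}\frac{\|B(\partial T)\|}{\theta(|T|)}\;.
\]
We write $|B|_\beta$ when $\omega(t)=t^\beta$ and $\theta(s)=s^{\beta/2}$. Let $\Omega_\beta$ be the space where this norm is finite, and $\Omega^1_\beta$ the closure in it of the smooth $1$-forms. Up to equivalent norms these are the spaces of \cite{CCHS}, and $\Omega^1_\beta$ embeds in $C^{\beta-1}$.

\paragraph{Rough Uhlenbeck compactness.}
The space $\RAF$ of rough additive functions in the axial gauge, its metric $\tn{\cdot\,;\cdot}$, and controlled gauge transformations are those of \cite{CKM}. We recall them in Section~\ref{sec:RUC}.

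\begin{theorem}[Rough Uhlenbeck compactness]\label{thm:RUC}
Let $\alpha\in(\frac13,\frac12)$ and $R\ge1$. To every $\bA=(A,\mathbb A)\in\RAF$ with $\tn\bA\le R$ one can assign a controlled gauge transformation $g\in\mathfrak G_A^{2\alpha}$ such that $A^g\in\Omega^1_{2\alpha}$ and, for all $\beta\in(0,2\alpha]$,
\[
|A^g|_\beta\le CR^{\frac{2+\beta}{2\alpha}-1}\tn\bA\;,\qquad
|A^g-\bar A^{\bar g}|_\beta\le CR^{\frac{2+\beta}{2\alpha}-1}\tn{\bA;\bar\bA}\;.
\]
Here $\bar g$ is assigned to $\bar\bA$, and $C$ depends only on $\alpha$ and $G$. For $G=\mathrm U(1)$, the space $\Omega^1_{2\alpha}$ cannot be replaced by $\Omega_\beta$ for any $\beta>2\alpha$.
\end{theorem}

This contains \cite[Thm.~1.1]{CKM}. The power of $R$ is the one in the refined estimate of \cite[Sec.~6.2]{CKM}.

A \emph{holonomy field} is a continuous map $U\colon\Lambda^2\to G$ such that $U(x,y)U(y,z)=U(x,z)$ for collinear $x,y,z$. A continuous $g\colon\Lambda\to G$ acts by $U^g(x,y)=g(x)U(x,y)g(y)^{-1}$. We put $U(\partial T)=U(x,y)U(y,z)U(z,x)$. For $\beta>\frac12$, each $B\in\Omega_\beta$ defines a holonomy field $\hol B$ by Young integration.

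\begin{theorem}\label{thm:hol}
Let $\alpha\in(\frac13,\frac12)$, and let $U$ be a holonomy field with $\|U(\partial T)-1\|\le K|T|^\alpha$ for all triangles $T$. Then $U^g=\hol B$ for some continuous $g$ and some $B\in\Omega_{2\alpha}$ with
\[
|B|_{2\alpha}\le C(K+K^{1/\alpha})\;,
\]
where $C$ depends only on $\alpha$ and $G$. For $G=\mathrm U(1)$ this bound is sharp up to the value of $C$.
\end{theorem}

\paragraph{Gauge-fixed YM measure.}
Let $\Sigma$ be $\Lambda$ or a compact connected smooth surface, possibly non-orientable or with boundary. Let $\mu$ be an area measure with smooth positive density. Give $\Sigma$ an auxiliary metric of constant curvature with geodesic boundary (the Euclidean metric for $\Lambda$). It need not induce $\mu$. Locally there are coordinates in which geodesics are straight, and every convex quadrilateral in the plane is a projective image of $\Lambda$. So each small convex geodesic quadrilateral has a smooth identification with $\Lambda$ that takes geodesics to segments. We call it a \emph{chart}.

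Fix finitely many charts $V_i$ whose interiors cover $\Sigma$, using a single chart if $\Sigma=\Lambda$. In each isomorphism class of principal $G$-bundles fix a smooth bundle $P$, with smooth trivialisations over the charts and transition functions $\tau_{ij}$. For $\beta>\frac12$, a \emph{connection of class $\Omega^1_\beta$} on $P$ is a family $B=(B_i)$ in $\Omega^1_\beta$ with $\hol B_i=(\hol B_j)^{\tau_{ij}}$ on overlaps. A \emph{representative} of the YM measure is a random pair $(P,B)$ whose holonomies have the YM law (Definition~\ref{def:YM}). Put
\[
\omega_*(t)=t\log^{3/4}(e+1/t)\;,\qquad\theta_*(s)=\big(s\log(e+1/s)\big)^{1/2}\;,\qquad |B|_*=\max_i|B_i|_{\omega_*,\theta_*}\;.
\]

\begin{theorem}[Gauge-fixed YM measure]\label{thm:YM}
The YM measure on $\Sigma$ has a representative $(P,B)$, of class $\Omega^1_\beta$ for every $\beta\in(\frac12,1)$, such that almost surely
\[
|B|_*\le C_P\,\Xi\;,\qquad\text{where }\E\exp(c\,\Xi^2)<\infty\text{ for some }c>0\;.
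\]
Here $C_P$ is a deterministic constant attached to each bundle. In particular, $|B|_*$ has Gaussian tails whenever there are finitely many bundles, for instance if $\partial\Sigma\neq\varnothing$ or $G$ is semisimple.
\end{theorem}

\begin{theorem}[Optimality]\label{thm:lower}
Let $\beta\in(\frac12,1)$. There is $c>0$ such that every representative of class $\Omega^1_\beta$ satisfies, almost surely and in each chart,
\[
\liminf_{r\downarrow0}\sup_{|x-y|\le r}\frac{\|B_i(x,y)\|}{\omega_*(r)}\ge c\;,\qquad
\liminf_{s\downarrow0}\sup_{|T|\le s}\frac{\|B_i(\partial T)\|}{\theta_*(s)}\ge c\;.
\]
If $\Sigma=\Lambda$, then also $\E\exp(a|B|_*^b)=\infty$ for all $a>0$ and $b>2$.
\end{theorem}

\paragraph{Proof outline.}
Section~\ref{sec:fields} recovers a $1$-form from a holonomy field that is already in a good gauge. Section~\ref{sec:small} constructs that gauge when the holonomies are small. Each step of the construction solves a linear flow problem on a grid. For the YM measure we pass from mesh $r$ to mesh about $r^{5/4}$. This step is short enough for the commutator errors to be summable, and long enough for the logarithmic costs to form a geometric series. Section~\ref{sec:patch} patches squares of different sizes. Theorems~\ref{thm:RUC} and~\ref{thm:hol} are proved in Section~\ref{sec:RUC}, and Theorems~\ref{thm:YM} and~\ref{thm:lower} in Section~\ref{sec:YM}.

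\subsection{Notation and preliminaries}

Matrices carry the operator norm. Constants in $\lesssim$ and $O(\cdot)$ may depend on $G$ and on the moduli. A statement about a square $Q$ of side $r_Q$ holds \emph{after rescaling} if it holds for the pullback under the homothety $\Lambda\to Q$. We put $\lg h=\chi(\|h-1\|)\log h\in\fg$ for $h\in G$, where $\chi$ is a cutoff that equals $1$ near $0$ and has small support. This map is $\Ad$-equivariant, and $\lg h^{-1}=-\lg h$.

\paragraph{Moduli.}
We treat two cases together. In the \emph{H\"older case}, $\omega(t)=t^{2\alpha}$, $\theta(s)=s^\alpha$ and $\nu=2\alpha$, where $\alpha\in(\frac13,\frac12)$. In the \emph{logarithmic case}, $(\omega,\theta)=(\omega_*,\theta_*)$ and $\nu=\frac9{10}$. In both cases $\nu>\frac23$, the moduli increase, $\omega(t)/t$ decreases, and $\theta^2$ is concave. For $\lambda\le1$ and bounded $s,t$,
\begin{equation}\label{eq:mod}
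\omega(\lambda t)\lesssim\lambda^\nu\omega(t)\;,\quad\theta(\lambda s)\lesssim\lambda^{\nu/2}\theta(s)\;,\quad s^{2\nu-1}\lesssim\theta(s)\;,\quad\theta(t^2)\lesssim\omega(t)\;.
\end{equation}
All constants and thresholds below are locally uniform in $\alpha$.

\paragraph{Banach algebras.}
We allow additive functions with values in a unital Banach algebra $\cA$, and holonomy fields with values in its invertible elements. Write $U(x_0,\dots,x_n)=U(x_0,x_1)\cdots U(x_{n-1},x_n)$, and
\[
[U]_\theta=\sup_{|T|>0}\frac{\|U(\partial T)-1\|}{\theta(|T|)}\;,\qquad\|U\|_\theta=[U]_\theta+\sup_{x\ne y}\frac{\|U(x,y)-1\|}{\theta(|x-y|)}\;.
\]
For unitary fields $[U]_\theta$ is gauge invariant. In the \emph{radial gauge} $g(x)=U(0,x)$ we have $U^g(x,y)=U(0,x,y,0)$, and so $\|U^g\|_\theta\le2[U]_\theta$.

For $\delta>0$, let $\cA_\delta$ be $\cA\oplus\cA$ with the norm $\max(\|a\|,\|\bar a\|)+\delta^{-1}\|a-\bar a\|$. This is again a unital Banach algebra. An estimate that is uniform over Banach algebras thus becomes a Lipschitz estimate when it is applied in $\cA_\delta$.

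\paragraph{Sewing.}
We use the additive sewing lemma \cite[Lem.~4.2]{FH} and two standard consequences of the multiplicative one \cite{FPM}. The constants do not depend on $\cA$.

First, let $B$ be additive with $\|B(x,y)\|\le M|x-y|^\beta$, where $\beta>\frac12$. Then $\hol B$ is the unique function that is multiplicative along lines and satisfies, for small $M|x-y|^\beta$,
\begin{equation}\label{eq:young}
\hol B(x,y)=1+B(x,y)+O(M^2|x-y|^{2\beta})\;.
\end{equation}
If $B\in\Omega_\beta$, then $B$ and $\hol B$ are continuous.

Second, let $\alpha>\frac13$. Suppose that $\sa_{s,t}=\sa_{s,u}+\sa_{u,t}$ and $\sb_{s,t}=\sb_{s,u}+\sb_{u,t}+\sa_{s,u}\sa_{u,t}$ for $0\le s\le u\le t\le1$. Suppose also that $\|\sa_{s,t}\|\le\eps|t-s|^\alpha$ and $\|\sb_{s,t}\|\le\eps|t-s|^{2\alpha}$, with $\eps$ small. Then the products of $1+\sa+\sb$ along partitions of $[s,t]$ converge to
\begin{equation}\label{eq:rough}
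y_{s,t}=1+\sa_{s,t}+\sb_{s,t}+O(\eps^2|t-s|^{3\alpha})\;.
\end{equation}

\section{Holonomy fields}\label{sec:fields}

\subsection{From holonomies to additive functions}

\begin{lemma}\label{lem:log}
Let $U$ be an $\cA$-valued holonomy field with $[U]_\theta\le\eps$ and $\|U(x,y)-1\|\le\eps\,\omega(|x-y|)$. If $\eps$ is small enough, depending only on the moduli, then $U=\hol B$ with $|B|_{\omega,\theta}\lesssim\eps$. Here $B(x,y)$ is the limit of $\sum_i\log U(x_i,x_{i+1})$ along partitions of $[x,y]$.
\end{lemma}

\begin{proof}
For $y\in[x,z]$ we have $\log U(x,z)=\log U(x,y)+\log U(y,z)+O(\eps^2|x-z|^{2\nu})$. By sewing, the limit $B$ exists, is additive, and satisfies
\begin{equation}\label{eq:Blog}
B(x,y)=\log U(x,y)+O(\eps^2|x-y|^{2\nu})\;.
\end{equation}
This gives the bound on segments, and $U=\hol B$ by \eqref{eq:young}.

An altitude cuts any triangle into two right triangles. So it remains to bound $B(\partial T)$ for a right triangle with legs $L\ge W$. Parametrise the long leg and the hypotenuse affinely by $x_t$ and $y_t$, $t\in[0,1]$, starting from their common vertex. For $I=[s,t]$ let $T_I$ be the trapezium $(x_s,x_t,y_t,y_s)$, based at $x_s$. If $u$ is the midpoint of $I$, then
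\[
U(\partial T_I)=U(x_s,x_u)\,U(\partial T_{[u,t]})\,U(x_s,x_u)^{-1}\,U(\partial T_{[s,u]})\;.
\]
Choose $n_0$ with $W\le2^{-n_0}L<2W$, and let $|I|=2^{-n}$ with $n<n_0$. The diameter of $T_I$ is $O(2^{-n})$, so each factor on the right is $1+O(\eps2^{-n\nu})$. The second factor is also $1+O(\eps\theta(2^{-n}LW))$, because a trapezium is a union of two triangles. Hence
\[
\|\log U(\partial T_I)-\log U(\partial T_{[s,u]})-\log U(\partial T_{[u,t]})\|\lesssim\eps^22^{-3n\nu/2}\theta(LW)\;.
\]
Since $3\nu/2>1$, the sum of these errors over all dyadic $I$ with $n<n_0$ is $O(\eps^2\theta(LW))$. At level $n_0$ there are at most $L/W$ trapezia, each of diameter $O(W)$. For these, \eqref{eq:Blog} gives $\log U(\partial T_I)=B(\partial T_I)+O(\eps^2W^{2\nu})$. The total error at this level is $O(\eps^2LW^{2\nu-1})$, which is $O(\eps^2\theta(LW))$ by \eqref{eq:mod}. Therefore $B(\partial T)=\log U(\partial T)+O(\eps^2\theta(|T|))$.
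\end{proof}

\subsection{Approximation by smooth forms}

An element of $\Omega_\beta$ need not be a $1$-form. An example is $B(x,x+v)=b(v)$, with $b$ odd, $1$-homogeneous and smooth away from $0$, but not linear. The next condition rules this out. Let $T_{y,v}$ be the triangle $(y,y+v_1e_1,y+v)$. For a $G$-valued field $U$ put $\Theta^v_t(y)=t^{-1}\lg U(\partial T_{y,tv})$, with value $0$ if the triangle leaves $\Lambda$.

\begin{definition}
The field $U$ is \emph{tensorial} if, for each $v\in\mathbb Q^2$ with $v_1>0$, the functions $\Theta_t^v$ tend to $0$ weakly in $L^2(\Lambda)$ along some sequence $t\downarrow0$.
\end{definition}

A gauge transformation replaces $\Theta^v_t$ by $\Ad_g\Theta^v_t$, so this property is gauge invariant.

\begin{lemma}\label{lem:closure}
If $B\in\Omega_{\beta'}$ with $\beta'\in(\frac12,1)$ and $\hol B$ is tensorial, then $B\in\Omega^1_\beta$ for all $\beta<\beta'$.
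\end{lemma}

\begin{proof}
Fix a smooth probability density $\psi$ with compact support in the interior of $\Lambda$. For $\kappa\in(0,1)$ let
\[
B_\kappa(x,y)=\int\psi(z)B\big((1-\kappa)x+\kappa z,(1-\kappa)y+\kappa z\big)\,dz\;.
\]
This is additive on a neighbourhood of $\Lambda$. We have $|B_\kappa|_{\beta'}\le|B|_{\beta'}$, and $B_\kappa\to B$ uniformly as $\kappa\to0$. By interpolation $|B_\kappa-B|_\beta\to0$. It thus suffices to show that $B_\kappa$ is a smooth $1$-form.

A change of variables gives $F(x,v):=B_\kappa(x,x+v)=\int\phi_x(y)B(y,y+(1-\kappa)v)\,dy$, where $\phi_x$ is a test function that depends smoothly on $x$. So $F$ is smooth in $x$, with derivatives continuous in $(x,v)$. For small $a>0$, additivity gives
\[
F(x,tv)=\frac1a\int_t^{t+a}F(x,sv)\,ds-\frac1a\int_0^aF(x+tv,sv)\,ds\;.
\]
Hence $b(x,v)=\partial_tF(x,tv)|_{t=0}$ exists. It is smooth in $x$, continuous, odd and $1$-homogeneous in $v$, and $F(x,v)=\int_0^1b(x+sv,v)\,ds$. By \eqref{eq:young}, $B(\partial T)=\lg\hol B(\partial T)+O(t^{2\beta'})$ for triangles of diameter $O(t)$. Therefore
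\[
v_1b(x,e_1)+v_2b(x,e_2)-b(x,v)=\lim_{t\downarrow0}t^{-1}B_\kappa(\partial T_{x,tv})=(1-\kappa)\lim_{t\downarrow0}\int\phi_x\Theta_t^v\;.
\]
The right side vanishes for rational $v$ with $v_1>0$. So $b$ is linear in $v$.
\end{proof}

\section{Gauge fixing for small fields}\label{sec:small}

\subsection{Scales and flows}

Put $r_0=1$ and $r_{n+1}=r_n/m_n$. Here $m_n=2$ in the H\"older case and $m_n=1+\lfloor r_n^{-1/4}\rfloor$ in the logarithmic case. Let $w_n=\omega(r_n)/r_n$. The ratios $w_{n+1}/w_n$ exceed $1$, and they tend to $2^{1-2\alpha}$ and $(5/4)^{3/4}$ respectively. So for some $c_0>0$,
\begin{equation}\label{eq:scales}
(1+c_0)w_n\le w_{n+1}\lesssim w_n\;,\qquad m_n^3\,\omega(r_n)\lesssim1\;.
\end{equation}
Let $\Lambda_n$ be the square grid of mesh $r_n$ in $\Lambda$.

Consider a square $Q$ with lower left corner $o$, divided into $m\times m$ cells. The \emph{lasso} of a cell $p$ runs from $o$ to the right, then up to the lower left corner of $p$, anticlockwise around $p$, and back the same way. Its holonomy is denoted by $Y_p$. For an antisymmetric function $f$ on oriented edges, $df(p)$ is the anticlockwise sum around $p$. A \emph{flow} for a family $X=(X_p)$ is such an $f$ with
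\[
f=0\text{ on }\partial Q\;,\qquad df(p)=X_p-\bar X\;,
\]
where $\bar X$ is the mean of the $X_p$. Solving along a fixed spanning tree of the dual graph gives a flow $\Pi_mX$. It is a linear function of $X$ with real coefficients, and $\max\|\Pi_mX\|\le2m^2\max\|X_p\|$.

\subsection{Construction of the gauge}

\begin{proposition}\label{prop:small}
There is $\eps_0>0$ with the following property. Let $U$ be an $\cA$-valued holonomy field with $\|U\|_\theta\le\eps\le\eps_0$. Suppose that for every $n$ and every square $Q$ of $\Lambda_n$, divided into the cells of $\Lambda_{n+1}$, we are given a flow $f_Q$ for $(\log Y_p)$ with
\begin{equation}\label{eq:flow}
\max\|f_Q\|\le\eps\,\omega(r_{n+1})\;.
\end{equation}
Then there are a continuous $g$, equal to $1$ at the corners, and an additive $B$ such that $U^g=\hol B$ and $|B|_{\omega,\theta}\lesssim\eps$. On each side $[u,v]$ of $\Lambda$,
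\begin{equation}\label{eq:side}
U^g(u,u+t(v-u))=\exp(t\log U(u,v))\;,\qquad t\in[0,1]\;.
\end{equation}
The constants depend only on the moduli. If $U$ takes values in $G$, the flows take values in $\fg$, and $\eps_0$ is small depending on $G$, then $g$ takes values in $G$ and $B$ in $\fg$.
\end{proposition}

\begin{proof}
We define $g$ on the vertices of $\Lambda_n$ by induction, maintaining
\begin{equation}\label{eq:ind}
\|g^{\pm1}\|\le2\;,\qquad M_n:=\max_{e\text{ edge of }\Lambda_n}\|\log U^g(e)\|\le C_1\eps\,\omega(r_n)\;.
\end{equation}
We choose $C_1$ first and then $\eps_0$. For $n=0$ take $g=1$, so that \eqref{eq:ind} holds for large $C_1$. Assume \eqref{eq:ind} at level $n$, and put $m=m_n$ and $\eta=(C_1+1)\eps\,\omega(r_n)$. By \eqref{eq:scales} we may assume that $m^3\eta$ is small. The implicit constants in Steps 1 and 2 do not depend on $C_1$.

\emph{Step 1: edges.} For an edge $e=(u,v)$ of $\Lambda_n$ let $a_e=\log U^g(e)$. At the new vertices $x=u+t(v-u)$ put $g(x)=e^{-ta_e}g(u)U(u,x)$. Each of the $m$ pieces of $e$ then has holonomy $e^{a_e/m}$ in the gauge $g$.

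\emph{Step 2: squares.} Fix a square $Q$ of $\Lambda_n$ with lower left corner $o$. Define a provisional gauge $k$ by $k=g$ on $\partial Q$ and $k(x)=g(o)U(o,x)$ at interior vertices. Every triangle in $Q$ based at $o$ has holonomy $1+O(\eta)$ in this gauge, by \eqref{eq:mod} and \eqref{eq:ind}. We have $U^k(o,x)=1$ at interior vertices. At boundary vertices, comparison with a path along at most two sides gives $U^k(o,x)=1+O(\eta)$. So for any two vertices,
\[
U^k(x,y)=U^k(o,x)^{-1}\,U^k(o,x,y,o)\,U^k(o,y)=1+O(\eta)\;.
\]
Let $u(e)=\log U^k(e)=O(\eta)$ on the edges of $\Lambda_{n+1}$ in $Q$. The tail of a lasso consists of two segments, so its holonomy is $1+O(\eta)$. Hence
\[
du(p)=g(o)(\log Y_p)g(o)^{-1}+\zeta_p\;,\qquad\zeta_p=O(\eta^2)\;.
\]

Let $\bar a$ be the linear interpolation of the boundary values of $u$. On a horizontal edge at relative height $j/m$ it equals $m^{-1}((1-\frac jm)a_{\rm bottom}+\frac jma_{\rm top})$, with all edges oriented to the right. Vertical edges are treated likewise. Then $\|\bar a\|\le M_n/m$, and $\bar a=u$ on $\partial Q$. Moreover $d\bar a$ is constant, so it equals the mean of $du$. Put
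\[
v=\bar a+g(o)f_Qg(o)^{-1}+\Pi_m\zeta\;.
\]
Then $v=u$ on $\partial Q$, $dv=du$, and $v=O(\eta)$. So $u(x,y)-v(x,y)=\phi(y)-\phi(x)$ for a function $\phi=O(m\eta)$ that vanishes on $\partial Q$. Define $g=e^\phi k$ on the vertices of $Q$. On each edge,
\[
\log U^g(x,y)=\log\big(e^{\phi(x)}e^{u(x,y)}e^{-\phi(y)}\big)=v(x,y)+O(m^2\eta^2)\;.
\]
Thus $M_{n+1}\le M_n/m+4\eps\,\omega(r_{n+1})+O(m^2\eta^2)$. Dividing by $r_{n+1}$ and using \eqref{eq:scales},
\[
\frac{M_{n+1}}{r_{n+1}}\le\Big(\frac{C_1}{1+c_0}+4+O\big((C_1+1)^2\eps\big)\Big)\eps w_{n+1}\;.
\]
This is at most $C_1\eps w_{n+1}$ if $C_1$ is large and $\eps_0$ is then small.

To bound $g$, join $o$ to a vertex $x$ by a horizontal and a vertical segment, and call this path $\gamma$. Then $g(x)=U^g(\gamma)^{-1}g(o)U(\gamma)$. Here $U(\gamma)=1+O(\eps\theta(r_n))$, and $U^g(\gamma)=1+O(mM_{n+1})=1+O(C_1\eps\,\omega(r_n))$. These errors are summable in $n$. Hence $g^{\pm1}=1+O(C_1\eps)$, which completes the induction.

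\emph{Step 3: all segments.} Now $g$ is defined on the dense set $\Lambda_\infty$ of all vertices. For $x,y\in\Lambda_\infty$ let $\delta(x,y)=\log(1+\|U^g(x,y)-1\|)$. The function $a\mapsto\log(1+\|a-1\|)$ is subadditive under products. Using also \eqref{eq:mod},
\begin{equation}\label{eq:tri}
\delta(x,z)\le\delta(x,y)+\delta(y,z)+O\big(\eps\,\omega(\operatorname{diam}\{x,y,z\})\big)\;.
\end{equation}
If $x,y$ are vertices of $\Lambda_j$, we join them by a horizontal and a vertical segment and obtain
\begin{equation}\label{eq:lattice}
\delta(x,y)\lesssim\eps\big(|x-y|w_j+\omega(|x-y|)\big)\;.
\end{equation}
For $x\in\Lambda_\infty$ let $x_j$ be a nearest vertex of $\Lambda_j$. By \eqref{eq:lattice} at level $j+1$ and \eqref{eq:scales}, $\delta(x_j,x_{j+1})\lesssim\eps\,\omega(r_j)$. Summing with \eqref{eq:tri} gives $\delta(x_j,x)\lesssim\eps\,\omega(r_j)$, and the same holds for $\delta(x,x_j)$. Given $x\ne y$, put $t=|x-y|$ and take the least $j$ with $r_j\le t$. Then $w_j\lesssim\omega(t)/t$. Passing through $x_j$ and $y_j$, we get $\delta(x,y)\lesssim\eps\,\omega(t)$.

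The identity $g(y)=U^g(x,y)^{-1}g(x)U(x,y)$ now shows that $g^{\pm1}$ are uniformly continuous. So $g$ and the last bound extend to $\Lambda$, and \eqref{eq:side} follows from Step~1. Since $[U^g]_\theta\le4\eps$, Lemma~\ref{lem:log} provides $B$. The last assertion holds because we have used only products, conjugations, $\exp$, $\log$ near $1$, real linear combinations and limits.
\end{proof}

\begin{remark}\label{rem:holder}
In the H\"older case $\|\log Y_p\|\lesssim\eps\,\omega(r_{n+1})$. So the flows $f_Q=\Pi_2(\log Y_p)$ always satisfy \eqref{eq:flow}, with $\eps$ multiplied by a constant. With these flows, $g$ and $B$ are given by formulas that involve neither $\alpha$ nor the norm of $\cA$. In the algebra $\cA_\delta$ they are computed coordinate by coordinate.
\end{remark}

\section{Patching}\label{sec:patch}

We first add up estimates over a tiling.

\begin{lemma}\label{lem:sum}
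Let $\Lambda$ be tiled by finitely many axis-parallel squares $Q$. Let $B_Q$ be additive functions on the tiles which agree on common segments and satisfy $|B_Q|_{\omega,\theta}\le M$ after rescaling. They define an additive function $B$ on $\Lambda$ with
\[
|B|_{\omega,\theta}\lesssim M\Big(\sum_Qr_Q^{-2}\Big)^{1/2}.
\]
In the H\"older case, if all tiles have side $\sigma$, then $|B|_\beta\lesssim M\sigma^{-1-\beta/2}$ for $\beta\in(0,2\alpha]$.
\end{lemma}

\begin{proof}
Put $E=\sum r_Q^{-2}$. A segment of length $t$ is cut into pieces of lengths $t_Q$. Since $\omega(t_Q)^2\lesssim(t_Q/t)\,\omega(t)^2$ by \eqref{eq:mod},
\[
\sum\omega(t_Q/r_Q)\le\sum r_Q^{-1}\omega(t_Q)\le\sqrt E\Big(\sum\omega(t_Q)^2\Big)^{1/2}\lesssim\sqrt E\,\omega(t)\;.
\]
For a triangle $T$, each $T\cap Q$ is a union of at most five triangles. As $\sum r_Q^2=1$ and $\theta^2$ is concave, Cauchy--Schwarz and Jensen give
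\[
\sum\theta(|T\cap Q|/r_Q^2)\le\sqrt E\Big(\sum r_Q^2\,\theta(|T\cap Q|/r_Q^2)^2\Big)^{1/2}\le\sqrt E\,\theta(|T|)\;.
\]
This proves the first bound.

For the second, a segment of length $t$ contributes $O(M\max\{(t/\sigma)^\beta,t/\sigma\})=O(M\sigma^{-1}t^\beta)$. Let $T$ have longest side $L$ and corresponding height $W$. If $W\ge\sigma$, the bound on segments gives $\|B(\partial T)\|\lesssim ML/\sigma\lesssim M\sigma^{-1-\beta/2}(LW)^{\beta/2}$. If $W<\sigma$, then $T$ meets $O(1/\sigma)$ tiles, and Jensen gives $\|B(\partial T)\|\lesssim M\sigma^{-1+\beta/2}(|T|/\sigma^2)^{\beta/2}$.
\end{proof}

\begin{definition}\label{def:good}
A holonomy field with values in a compact connected group of unitary matrices is \emph{good} if $[U]_\theta\le\eps_0/2$ and it has flows, with values in the Lie algebra, that satisfy \eqref{eq:flow} with $\eps=\eps_0$. A square is good for $U$ if the restriction of $U$ to it is good after rescaling.
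\end{definition}

Goodness is gauge invariant, and Proposition~\ref{prop:small} applies to a good field in the radial gauge.

The universal cover of $G$ is $\tilde G=H\times\fz$, where $H$ is compact and simply connected and $\fz\cong\R^l$ is the centre of $\fg$. Fix a faithful unitary representation of $H$. A $G$-valued holonomy field $U$ has a unique continuous lift $\tilde U=(U^H,U^\fz)$ that is trivial on the diagonal. The lift is again a holonomy field, because the set of collinear triples is connected. In particular $U^\fz$ is additive.

Let $E(U)$ be the least value of $\sum r_Q^{-2}$ over finite tilings of $\Lambda$ by dyadic squares that are good for $U^H$. Let $\lambda(U)$ be the least integer $\lambda\ge1$ for which the $\mathrm U(1)^l$-valued field $\exp(iU^\fz/\lambda)$ is good. Define the gauge invariant quantity
\[
\Xi(U)=E(U)^{1/2}+\lambda(U)\in[1,\infty]\;.
\]
We say that a field is \emph{$D$-Lipschitz along a segment} if its value at $(x,y)$ is within $D|x-y|$ of the identity for all $x,y$ on the segment.

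\begin{proposition}[Patching]\label{prop:patch}
Let $\Xi=\Xi(U)<\infty$. Then $\|U^\fz(\partial\Lambda)\|\lesssim\Xi$. Let $\tilde g\colon\partial\Lambda\to\tilde G$ be continuous. Suppose that along each side of $\Lambda$ the $H$-component of $\tilde U^{\tilde g}$ is $D$-Lipschitz and its $\fz$-component is $D'$-Lipschitz. Then $\tilde g$ has a continuous extension to $\Lambda$ whose projection $g$ to $G$ has the following property. For every $D$-Lipschitz map $\tau\colon\Lambda\to G$,
\[
U^{\tau g}=\hol B\qquad\text{with}\qquad|B|_{\omega,\theta}\le C_D(\Xi+D')\;.
\]
\end{proposition}

\begin{proof}
The map $\tau$ lifts to $\tilde G$ with Lipschitz constant $O(D)$. So we may treat the two components separately.

\emph{The centre.} Apply Proposition~\ref{prop:small} to $\exp(iU^\fz/\lambda)$ with $\lambda=\lambda(U)$, and lift the gauge transformation. We obtain a continuous $\phi\colon\Lambda\to\fz$ such that $B_0(x,y)=U^\fz(x,y)+\phi(x)-\phi(y)$ has norm $O(\lambda)$ and is $O(\lambda)$-Lipschitz along the sides. This gives $\|U^\fz(\partial\Lambda)\|\lesssim\lambda$. The function $\tilde g^\fz-\phi$ is $O(\lambda+D')$-Lipschitz on $\partial\Lambda$, and we extend it to $\Lambda$ with a comparable constant. Adding the increments of an $L$-Lipschitz function changes the norm of $B_0$ by $O(L)$. This settles the centre.

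\emph{The group $H$.} We now write $U,g,\tau$ for the $H$-components. Take a tiling that attains $E(U)$. It arises from $\Lambda$ by repeatedly cutting squares into quarters. Whenever a square is cut, $g$ is already defined on its boundary. Put $g=1$ at its centre. For each segment $[u,v]$ from the centre to the midpoint of a side, write $U^g(u,v)=e^a$ with $\|a\|\lesssim1$, which is possible since $H$ is compact and connected. Define $g$ on $[u,v]$ by requiring $U^g(u,u+t(v-u))=e^{ta}$.

Each side of a tile is contained in one of these segments or in a side of $\Lambda$. So, after rescaling, $U^g$ is $C_D$-Lipschitz along the sides of every tile.

Fix a tile $Q$ and rescale it. Proposition~\ref{prop:small} gives $g_Q$ with $\|U^{g_Q}(x,y)-1\|\lesssim\omega(|x-y|)$, and $U^{g_Q}$ is $O(1)$-Lipschitz along the sides by \eqref{eq:side}. On $\partial Q$ put $k=gg_Q^{-1}$. Since $U^g(x,y)=k(x)U^{g_Q}(x,y)k(y)^{-1}$, the loop $k$ is $C_D$-Lipschitz.

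Such loops extend to $Q$ with a Lipschitz constant that depends only on $D$ and $H$. Indeed, by Arzel\`a--Ascoli each is uniformly close to one of finitely many Lipschitz loops, and can be joined to it by short geodesics. Each of those loops bounds a Lipschitz disc because $H$ is simply connected.

Extend $k$ in this way and put $g=kg_Q$ on $Q$. After rescaling,
\[
\|U^{\tau g}(x,y)-1\|\le C_D\,\omega(|x-y|)\;,\qquad[U^{\tau g}]_\theta\le\eps_0\;.
\]
Divide $Q$ into $j^2$ equal squares. By \eqref{eq:mod}, Lemma~\ref{lem:log} applies on each of them if $j=j(D)$ is large. The resulting additive functions agree on common segments. Lemma~\ref{lem:sum} then gives $|B|_{\omega,\theta}\le C_DE(U)^{1/2}$.
\end{proof}

\begin{corollary}\label{cor:square}
If $\Xi(U)<\infty$, then $U^g=\hol B$ for some $g$ and $B$ with $|B|_{\omega,\theta}\lesssim\Xi(U)$.
\end{corollary}

\begin{proof}
Choose $\tilde g$ so that $\tilde U^{\tilde g}$ is trivial along three sides and follows a shortest one-parameter subgroup along the fourth. Then $D\lesssim1$ and $D'=\|U^\fz(\partial\Lambda)\|\lesssim\Xi(U)$.
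\end{proof}

\section{Rough Uhlenbeck compactness}\label{sec:RUC}

In this section we are in the H\"older case.

\subsection{Holonomy fields with small triangles}

\begin{proof}[Proof of Theorem~\ref{thm:hol}]
Let $\eps_1>0$ be small. If $K\le\eps_1$, apply Proposition~\ref{prop:small} and Remark~\ref{rem:holder} in the radial gauge. Otherwise let $r$ be the largest dyadic number with $Kr^{2\alpha}\le\eps_1$.

For a triangle $T$ inside a square of side $r$, the holonomy stays near $1$ while $T$ is shrunk to a point. Hence $\tilde U(\partial T)$ is the lift of $U(\partial T)$ that lies near $1$, and
\[
\|U^H(\partial T)-1\|+\|U^\fz(\partial T)\|\lesssim K|T|^\alpha\;.
\]
By Remark~\ref{rem:holder} these squares are good for $U^H$, so $E(U)\le r^{-4}$. Summing over the squares as in Lemma~\ref{lem:sum} gives $\|U^\fz(\partial T)\|\lesssim r^{-2}|T|^\alpha$ for every triangle, so $\lambda(U)\lesssim r^{-2}$. Thus $\Xi(U)\lesssim K^{1/\alpha}$, and Corollary~\ref{cor:square} applies.

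For sharpness take $G=\mathrm U(1)$ and $U=\hol A$ with $A=iLx_2\,dx^1$, $L>0$. The hypothesis holds with $K=\min(L,2L^\alpha)$. If $U^g=\hol B$, then $B(\partial T)=A(\partial T)$ by continuity. Hence $|B|_{2\alpha}\gtrsim L\gtrsim K+K^{1/\alpha}$.
\end{proof}

\subsection{Rough additive functions}

We recall the definitions from \cite[Sec.~2]{CKM}. Consider pairs $\bA=(A,\mathbb A)$ of functions on segments $\ell$ of length at most $\frac14$, with values in $\fg$ and $\fg\otimes\fg$, which vanish on vertical segments. The function $A$ is additive, and $\mathbb A(\ell\sqcup\ell')=\mathbb A(\ell)+\mathbb A(\ell')+A(\ell)\otimes A(\ell')$ for consecutive collinear segments. Write $\ell\sim\ell'$ if the two segments have the same oriented horizontal projection, and let $\Area(\ell,\ell')$ be the area between them. Set
\begin{equation}\label{eq:axial}
\begin{aligned}
|A|_{\rm ax}&=\sup_\ell\frac{\|A(\ell)\|}{|\ell|^\alpha}+\sup_{\ell\sim\ell'}\frac{\|A(\ell)-A(\ell')\|}{\Area(\ell,\ell')^\alpha}\;,\\
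\|\mathbb A\|_{\rm ax}&=\sup_\ell\frac{\|\mathbb A(\ell)\|}{|\ell|^{2\alpha}}+\sup_{\ell\sim\ell'}\frac{\|\mathbb A(\ell)-\mathbb A(\ell')\|}{(|\ell|\vee|\ell'|)^\alpha\Area(\ell,\ell')^\alpha}\;.
\end{aligned}
\end{equation}
The metric is $\tn{\bA;\bar\bA}=|A-\bar A|_{\rm ax}+\|\mathbb A-\bar{\mathbb A}\|_{\rm ax}^{1/2}$, and $\tn\bA=\tn{\bA;0}$. The space $\RAF$ is the closure of the smooth forms $A_1dx^1$, equipped with their iterated integrals.

A map $g\in C^\alpha(\Lambda,G)$ lies in $\mathfrak G^{2\alpha}_A$ if $g(y)-g(x)=g'(x)A(x,y)+O(|x-y|^{2\alpha})$ for some $\alpha$-H\"older family of linear maps $g'$. Then $A^g(\ell)=\int_\ell\Ad_gd\bA-\int_\ell dg\,g^{-1}$ is defined by rough integration. The holonomy of $\bA$ solves $dy=y\,d\bA$ and takes values in $G$. It is given by \eqref{eq:rough}, with $\sa=A$ and $\sb$ the image of $\mathbb A$ under matrix multiplication.

\begin{proof}[Proof of Theorem~\ref{thm:RUC}]
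We define $g$ on the ball of radius $2R$. Take distinct $\bA,\bar\bA$ in this ball, and put $\delta=\tn{\bA;\bar\bA}/R\le4$. We work in $\cA=(\mathbb C^{N\times N})_\delta$. Let $\sa,\sb$ and the holonomy $U$ now denote the pairs formed from $\bA$ and $\bar\bA$.

\emph{Step 1: holonomy bounds.} Tile $\Lambda$ by squares of side $\sigma=1/j\le\frac18$, and suppose that $\eps=\sigma^\alpha R$ is small. Rescale one tile. The suprema in \eqref{eq:axial}, computed for $\sa$ and $\sb$ in $\cA$, are then $O(\eps)$. By \eqref{eq:rough}, $\|U(\ell)-1\|\lesssim\eps|\ell|^\alpha$.

Next let $\ell\sim\ell'$ be distinct, both parametrised by $[0,1]$. Their vertical distance is an affine function, so the area between their parts over $[s,t]$ is $O(|t-s|\Area(\ell,\ell'))$. Put $\delta'=\Area(\ell,\ell')^\alpha$. The increments of $\sa$ and $\sb$ along $\ell$ and $\ell'$ together satisfy the hypotheses of \eqref{eq:rough} in the algebra $\cA_{\delta'}$, with constant $O(\eps)$. Therefore
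\[
\|U(\ell)-U(\ell')\|\lesssim\eps\Area(\ell,\ell')^\alpha\;.
\]
A vertical line cuts any triangle into at most two triangles that have a vertical side. Their other two sides are related by $\sim$, and vertical holonomies equal $1$. Hence $\|U\|_\theta\lesssim\eps$. These bounds also show that $U$ is continuous.

\emph{Step 2: the gauge.} Fix $\sigma\asymp R^{-1/\alpha}$, depending only on $R,\alpha,G$, so that $\eps$ is a small constant. Apply Proposition~\ref{prop:small} on every tile, with the flows of Remark~\ref{rem:holder}. By \eqref{eq:side}, the gauge transformations of adjacent tiles agree on their common side. We obtain $(g,\bar g)$ and $(B,\bar B)$, where $g$ and $B$ depend only on $\bA$. Lemma~\ref{lem:sum} in $\cA$ gives
\[
|B-\bar B|_\beta\lesssim\delta\,\sigma^{-1-\beta/2}\lesssim R^{\frac{2+\beta}{2\alpha}-1}\tn{\bA;\bar\bA}\;.
\]
For $\bar\bA=0$ we have $\bar B=0$, which gives the bound on $|B|_\beta$.

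\emph{Step 3: $B=A^g$.} We return to the single function $\bA$. Since $g(y)=\hol B(x,y)^{-1}g(x)U(x,y)$, equations \eqref{eq:young} and \eqref{eq:rough} give
\begin{equation}\label{eq:gexp}
g(y)-g(x)=g(x)(\sa+\sb)-Bg(x)+O(|x-y|^{3\alpha})\;,
\end{equation}
where $\sa,\sb,B$ are evaluated at $(x,y)$. So $g\in\mathfrak G_A^{2\alpha}$, with $g'(x)$ equal to left multiplication by $g(x)$. Let $\sb^{\rm op}$ be the image of $\mathbb A$ under multiplication in the reverse order. Up to $O(|x-y|^{3\alpha})$, the two rough integrals that define $A^g(x,y)$ are
\[
g(x)(\sa+\sb-\sb^{\rm op})g(x)^{-1}\qquad\text{and}\qquad(g(y)-g(x))g(x)^{-1}-g(x)\sb^{\rm op}g(x)^{-1}\;.
\]
By \eqref{eq:gexp}, their difference is $B(x,y)+O(|x-y|^{3\alpha})$. Both $A^g$ and $B$ are additive and $3\alpha>1$, so they are equal.

\emph{Step 4: $B\in\Omega^1_{2\alpha}$.} Every point of the ball of radius $R$ is a limit of smooth forms from the ball of radius $2R$. By Step~2 it suffices to treat smooth $A$. Then $U(\ell)=1+O(|\ell|)$ and $U(\partial T)=1+O(|T|)$, so $U$ is tensorial. By interpolation, the smallness found in Step~1 persists, up to a factor $2$, for some exponent $\alpha'>\alpha$. The construction does not depend on the exponent, so $B\in\Omega_{2\alpha'}$. Now apply Lemma~\ref{lem:closure}.

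\emph{Step 5: sharpness.} Let $G=\mathrm U(1)$ and $\beta>2\alpha$, and choose $a\in(\alpha,\frac12)$ with $2a<\beta$. The form $A=ix_2^a\,dx^1$ is a limit of smooth forms in $C^\alpha$. By Jensen's inequality, $|\cdot|_{\rm ax}$ is bounded by a multiple of the $C^\alpha$ norm. Here $\mathbb A=\frac12A\otimes A$, so $A$ defines an element of $\RAF$. For $T=((0,0),(1,0),(1,s))$ and any $g$ we have $|A^g(\partial T)|=|A(\partial T)|=s^a/(1+a)$. Hence no non-zero multiple of $A$ can be moved into $\Omega_\beta$.
\end{proof}

\begin{remark}
Step 2 also applies, in the radial gauge, to a unitary field in any $C^*$-algebra with $[U]_\theta\le K$. It gives a skew-adjoint additive function with $|B|_{2\alpha}\le C_\alpha(1+K)^{1/\alpha}K$, where $C_\alpha$ does not depend on the algebra. This covers the planar master field \cite{Lev17}, whose triangle holonomies satisfy $\|U(\partial T)-1\|\le2|T|^{1/2}$ by \cite{Bia}. The regularity of that field is also asked about in \cite{CKM}.
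\end{remark}

\section{Gauge-fixed Yang--Mills measure}\label{sec:YM}

From now on we are in the logarithmic case.

\subsection{The holonomy process}

Let $q_s$ be the law of Brownian motion $Y_s$ on $G$ started at $1$, and also its density. Consider a finite graph on $\Sigma$ with geodesic edges, which contains $\partial\Sigma$ and whose faces $F$ are discs. The Driver--Sengupta law of its edge variables is
\begin{equation}\label{eq:DS}
Z^{-1}\prod_Fq_{\mu(F)}(h(\partial F))\prod_edh(e)\;.
\end{equation}
These laws are consistent under refinement \cite{Lev03,Lev10}. They define a multiplicative process $h$ indexed by piecewise geodesic paths, the YM measure with free boundary conditions.

\begin{definition}\label{def:YM}
A random pair $(P,B)$ is a \emph{representative} if, for any finite family of piecewise geodesic loops with a common base point, the holonomies of $B$ and the values of $h$ have the same law modulo simultaneous conjugation.
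\end{definition}

We use the following standard facts about Brownian motion on $G$. The variables $Y_s$ and $Y_s^{-1}$ have the same law. If $W$ is the driving Brownian motion in $\fg$, then
\begin{equation}\label{eq:BM}
\P(\|Y_s-1\|>u)\le Ce^{-cu^2/s}\;,\qquad\E\|\lg Y_s-W_s\|\le Cs\;.
\end{equation}
The second bound follows from the It\^o form of $dY=Y\circ dW$.

Let $\Sigma=\Lambda$ and $\mu=\rho\,dx$. Gauge fixing \eqref{eq:DS} along a spanning tree gives the following familiar facts. The holonomy around a triangle $T$ has law $q_{\mu(T)}$. The lassos $Y_p$ of a subdivided square are independent, with laws $q_{\mu(p)}$. Two simple lassos that meet only at their base point and enclose disjoint regions are independent as well.

For a unitary field, write $N(x,y,z)=\|U(x,y,z,x)-1\|$. This is symmetric in its arguments, and
\begin{equation}\label{eq:tetra}
N(x,y,z)\le N(x',y,z)+N(x,x',y)+N(x,x',z)\;.
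\end{equation}
In the same way, replacing $x$ by $x'$ changes $h(0,x,y,0)$ by at most $N(0,x,x')+N(x,x',y)$. Both triangles have area $O(|x-x'|)$. By \eqref{eq:BM} and Kolmogorov's criterion, $U(x,y)=h(0,x,y,0)$ has a continuous version. It is a holonomy field, and we denote its law by $\P_\rho$. We need three properties of this law.

\begin{itemize}
\item[(a)] \emph{Lifts.} The description by independent lassos also makes sense for $\tilde G$, and $\tilde G\to G$ maps Brownian motion to Brownian motion. By uniqueness of lifts, $U^H$ is the YM field for $H$, and $\exp(iU^\fz/\lambda)$ is the YM field for $\mathrm U(1)^l$ with density $\rho/\lambda^2$.
\item[(b)] \emph{Independence.} After rescaling, the restriction of $U$ to a square $Q$ is gauge equivalent to the YM field with density $r_Q^2\rho$. Gauge invariant functions of the restrictions to dyadic squares with disjoint interiors are independent. Indeed, integrating out the interior of a square in \eqref{eq:DS} leaves a central function of its boundary holonomy. For central functions $f_F$ on a planar graph, $\int\prod_Ff_F(h(\partial F))\,dh=\prod_F\int f_F$, as one sees by removing outer edges one at a time.
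\item[(c)] \emph{Charts.} For a chart $V$ of a general surface, the field $h(0,x,y,0)$ on $V$ has a continuous version $U_V$ whose law is at most $C\,\P_\rho$. Here $\rho$ is the density of $\mu$ in the chart. Indeed, by consistency the integral over the edges outside $V$ in \eqref{eq:DS} can be computed in a fixed graph, and so it is bounded.
\end{itemize}

\begin{lemma}\label{lem:tensor}
Under $\P_\rho$ the field $U$ is almost surely tensorial.
\end{lemma}

\begin{proof}
Fix $v$. The variable $\Theta_t^v(y)$ is $t^{-1}$ times the function $\lg$ of a lasso with tail $[0,y]$ that encloses area $O(t^2)$. It is centred and has second moment $O(1)$. If $y,y'$ are interior points not collinear with $0$, then $\Theta^v_t(y)$ and $\Theta^v_t(y')$ are independent for small $t$. By dominated convergence, $\int\phi\,\Theta_t^v\to0$ in $L^2(\P_\rho)$ for each bounded $\phi$. Choose a deterministic sequence $t\downarrow0$ along which this convergence is almost sure for a countable family of $\phi$ that is dense in $L^2(\Lambda)$. By Fatou's lemma, almost surely some subsequence is bounded in $L^2(\Lambda)$. It then converges weakly to $0$.
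\end{proof}

\subsection{Optimal flows}

For a set $S$ of cells in an $m\times m$ square $Q$, let $\partial S$ be the set of edges adjacent to exactly one cell of $S$. Let $\partial^\circ S$ consist of those not on $\partial Q$. Define the norm
\[
\cS(X)=\max_{S\ne\varnothing}\frac{\|\sum_{p\in S}X_p\|}{|\partial S|}\;.
\]

\begin{theorem}[\cite{LS,Tal,DW}]\label{thm:LS}
If $\gamma=(\gamma_p)$ are independent standard real Gaussians and $m\ge2$, then $c\log^{3/4}m\le\E\,\cS(\gamma)\le C\log^{3/4}m$.
\end{theorem}

See Theorem~1.6, Proposition~2.2 and the argument following it in the arXiv version of \cite{DW}. The sets there are connected. This is no loss, since both the sum and the boundary are additive over components. As $|\partial S|\ge4|S|^{1/2}$, the function $\cS$ is $1$-Lipschitz for the Euclidean norm, so Gaussian concentration applies to it.

\begin{lemma}\label{lem:cut}
Every real family $X$ has a flow with $\max|f|\le18\,\cS(X)$.
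\end{lemma}

\begin{proof}
By the max-flow min-cut theorem on the dual graph, it suffices to show that
\[
\Big|\sum_{p\in S}(X_p-\bar X)\Big|\le18\,\cS(X)|\partial^\circ S|\qquad\text{for all }S\;.
\]
Passing to the complement, assume that $|S|\le m^2/2$. We have $|\bar X|\le4\cS(X)/m$ and $|S|\le m|\partial S|/4$. So the left side is at most $2\cS(X)|\partial S|$, and it remains to check that $|\partial S|\le9|\partial^\circ S|$.

If $S$ contains a full row, then at least $m/2$ columns meet both $S$ and its complement. So $|\partial^\circ S|\ge m/2$, while $\partial Q$ has $4m$ edges. The same holds if $S$ contains a full column. Otherwise, each row or column that meets $S$ contributes at least one edge to $\partial^\circ S$ and at most two edges on $\partial Q$.
\end{proof}

\begin{proposition}\label{prop:good}
If $\rho\le t$, then $\P_\rho(U\text{ is not good})\le Ce^{-c/t}$, where $C,c$ depend only on $G$.
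\end{proposition}

\begin{proof}
We may assume that $t$ is small. Fix a small $\eps_1>0$.

\emph{Triangles.} There are $O(2^{6j})$ triangles with vertices in $2^{-j}\mathbb Z^2\cap\Lambda$. By \eqref{eq:BM} and a union bound, outside an event of probability $Ce^{-c/t}$ all of them satisfy $N(T)\le\eps_1(|T|(j+1))^{1/2}$, for all $j\ge0$. Let $T$ be any triangle, with $2^{-j}\le|T|<2^{1-j}$. Let $T_i$ be obtained by rounding its vertices to $2^{-i}\mathbb Z^2$. Then $|T_j|\lesssim2^{-j}$. Moving one vertex at a time and using \eqref{eq:tetra},
\[
N(T_{i+1})\le N(T_i)+O\big(\eps_1(2^{-i}(i+2))^{1/2}\big)\;.
\]
Summing over $i\ge j$ gives $[U]_\theta\lesssim\eps_1$. In particular $\log Y_p=\lg Y_p$ for all lassos.

\emph{Flows.} Fix a square of $\Lambda_n$, and put $m=m_n$ and $r=r_{n+1}$. Let $X_p$ be one coordinate of $\lg Y_p$ in an orthonormal basis of $\fg$. These variables are independent and symmetric. By \eqref{eq:BM}, there is a constant $K\ge1$ with $\P(|X_p|>u)\le K\,\P(K\sqrt t\,r|\gamma_p|>u)$ for all $u>0$. The contraction principle \cite[Lem.~4.6]{LT} then gives $\E\,\Phi(\cS(X))\le\E\,\Phi(K^2\sqrt t\,r\cS(\gamma))$ for every convex $\Phi\ge0$. By Theorem~\ref{thm:LS} and Gaussian concentration,
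\[
\E\,e^{s\cS(X)}\le\exp\big(Cs\sqrt t\,r\log^{3/4}m+Cs^2tr^2\big)\;,\qquad s>0\;.
\]
Since $\log^{3/4}m\le w_{n+1}$ and $t$ is small, it follows that
\[
\P\big(\cS(X)>\eps_1\omega(r)\big)\le\exp(-cw_{n+1}^2/t)\;.
\]
There are $r_n^{-2}$ squares at level $n$, and $w_{n+1}^2\ge\log(e+1/r_{n+1})$. So the sum of these probabilities over all coordinates, squares and levels is at most $Ce^{-c/t}$. Off this event, Lemma~\ref{lem:cut} applied to each coordinate gives flows of size $O(\eps_1\omega(r_{n+1}))$. Their existence is a gauge invariant property. For small $\eps_1$, the field is therefore good.
\end{proof}

\begin{proposition}\label{prop:tails}
Under $\P_\rho$ we have $\E\exp(c\,\Xi(U)^2)<\infty$ for some $c>0$.
\end{proposition}

\begin{proof}
By (a) and Proposition~\ref{prop:good}, $\P(\lambda(U)>\lambda)\le Ce^{-c\lambda^2}$ for integers $\lambda\ge1$.

Call a dyadic square \emph{bad} if it is not good for $U^H$. By (b) and Proposition~\ref{prop:good}, $Q$ is bad with probability at most $C\exp(-c_1r_Q^{-2})$. So almost surely only finitely many squares are bad. Starting from $\Lambda$, cut bad squares into quarters until all tiles are good. Let $\mathcal M$ be the set of squares that were cut and that contain no smaller square that was cut. They are bad and have disjoint interiors. Every square that was cut contains one of them. Summing over ancestors,
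\[
E(U)\le1+16\sum_{Q\text{ cut}}r_Q^{-2}\le1+\frac{64}3\sum_{Q\in\mathcal M}r_Q^{-2}\;.
\]
Now sum over the possible values $\mathcal F$ of $\mathcal M$ and use the independence in (b). For $s<c_1$,
\[
\E\exp\Big(s\sum_{Q\in\mathcal M}r_Q^{-2}\Big)\le\sum_{\mathcal F}\prod_{Q\in\mathcal F}Ce^{(s-c_1)r_Q^{-2}}\le\prod_{Q\text{ dyadic}}\big(1+Ce^{(s-c_1)r_Q^{-2}}\big)<\infty\;.\qedhere
\]
\end{proof}

\subsection{Construction of the representative}

\begin{proof}[Proof of Theorem~\ref{thm:YM}]
If $\Sigma=\Lambda$, we replace Steps 1--3 by Corollary~\ref{cor:square} and Proposition~\ref{prop:tails}. Otherwise take a fine geodesic triangulation, and cut each triangle into three convex quadrilaterals. We call these the \emph{faces}. Each face $F$ is a chart, with origin $o_F$ and field $U_F$. By (c) and Proposition~\ref{prop:tails}, $\Xi=\max_F\Xi(U_F)$ has Gaussian tails.

\emph{Step 1: the bundle.} For $x\in F\cap F'$ put $\tau_{FF'}(x)=h(o_F,x,o_{F'})$. If $v$ is a common vertex of the two faces, this equals $U_F(x,v)h(o_F,v,o_{F'})U_{F'}(v,x)$, so it has a continuous version. These functions form a cocycle, and $U_F=U_{F'}^{\tau_{FF'}}$ on $F\cap F'$. They define a topological principal bundle with a parallel transport along piecewise geodesic paths. For any finite family of loops with a common base point, its holonomies almost surely agree with $h$ up to simultaneous conjugation.

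Let $P$ be the smooth model of this bundle. Trivialise $P$ smoothly over the faces, with transition functions $\sigma_{FF'}$ that depend only on $P$. An isomorphism between the two bundles is a family of continuous maps $g_F\colon F\to G$ with
\begin{equation}\label{eq:iso}
g_F\tau_{FF'}=\sigma_{FF'}g_{F'}\quad\text{on }F\cap F'\;.
\end{equation}

\emph{Step 2: the edges.} Start from any isomorphism $(g_F)$. For each edge $e=(x_t)_{t\in[0,1]}$, parametrised at constant speed, choose an adjacent face $F$. Lift the path $y(t)=U_F^{g_F}(x_0,x_t)$ to $\tilde G$, starting at $1$. Write its endpoint as $\exp a_e$, where $a_e=(a_e^H,a_e^\fz)$ and $\|a_e^H\|\lesssim1$. On $e$, multiply $g_F$ on the left by the contractible loop $e^{-ta_e}y(t)$. Change $g_{F'}$ on $e$ so that \eqref{eq:iso} still holds. Now $U_F^{g_F}(x_0,x_t)=e^{ta_e}$, and every restriction $g_F|_{\partial F}$ is still a contractible loop, so it lifts to $\tilde G$.

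Regard $a^\fz$ as a cellular $1$-cochain. For any face $F$, the $\fz$-component of the lifted field along an edge $e$ of $F$ is $\pm a_e^\fz+O_P(1)$. The error comes from the transition functions $\sigma$. The sum of these components around $F$ is $U_F^\fz(\partial F)$. By Proposition~\ref{prop:patch}, $\|da^\fz(F)\|\le C_P\Xi$. Hence $a^\fz$ is within $C_P\Xi$ of a closed cochain.

Let $\Gamma$ be the kernel of $\exp\colon\fz\to G$, which is a lattice of full rank. The condition of being closed has integer coefficients. So the closed $\Gamma$-valued cochains form a lattice of full rank in the closed $\fz$-valued cochains. There is thus a closed $\Gamma$-valued cochain $n$ with $\max_e\|a_e^\fz-n_e\|\le C_P\Xi$. Multiply the maps $g_F$ on each edge $e$ by the central loop $e^{tn_e}$. This replaces $a_e$ by $a_e-n_e$ and preserves \eqref{eq:iso}. Since $dn=0$, each $g_F|_{\partial F}$ remains contractible.

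\emph{Step 3: the faces.} On each face, the lift of $g_F|_{\partial F}$ now satisfies the hypothesis of Proposition~\ref{prop:patch} with $D=C_P$ and $D'=C_P\Xi$. Extend it by that proposition. Condition \eqref{eq:iso} involves only boundary values, so we again have an isomorphism. We use it to move the parallel transport to $P$.

The faces cut a chart $V_i$ into finitely many convex polygons. On $V_i\cap F$, the two trivialisations of $P$ differ by a fixed smooth map $\tau$. Extend $\tau$ to a Lipschitz map on $F$ by nearest-point retraction. After enlarging $C_P$, Proposition~\ref{prop:patch} shows that on $V_i\cap F$ the parallel transport is the holonomy of an additive function of norm at most $C_P\Xi$. The change of coordinates between $F$ and $V_i$ preserves segments, and distorts lengths and areas by bounded factors. Adding the finitely many pieces gives $B_i$ with $|B_i|_{\omega_*,\theta_*}\le C_P\Xi$. By construction $\hol B_i=(\hol B_j)^{\tau_{ij}}$ on overlaps.

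\emph{Step 4: conclusion.} The field $\hol B_i$ is gauge equivalent to $U_{V_i}$, which is almost surely tensorial by (c) and Lemma~\ref{lem:tensor}. Since $B_i\in\Omega_{\beta'}$ for all $\beta'<1$, Lemma~\ref{lem:closure} gives $B_i\in\Omega^1_\beta$ for all $\beta<1$.

Finally, the conditions relating the data $(U_F,\tau_{FF'})$ to $(P,(g_F),(B_i))$, including the bound, are Borel conditions in Polish spaces of continuous functions. We have shown that they can be met for almost all data. The Jankov--von Neumann theorem \cite[Thm.~18.1]{Kec} provides a measurable choice. By Step~1, $(P,B)$ is a representative.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Work in one chart, and write $B$ for $B_i$. Let $r=2^{-j}$ with $j$ large, and $m=\lfloor r^{-\kappa}\rfloor$ with $\kappa=(2\beta-1)/4$. Divide $[0,mr]^2$ into cells of side $r$, and put $X_p=\lg Y_p$.

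Under $\P_\rho$, \eqref{eq:BM} allows us to write $X_p=W_p+\zeta_p$ with $\E\|\zeta_p\|\lesssim r^2$. Here the $W_p$ are independent isotropic Gaussians with variances comparable to $r^2$. Take one coordinate of $W$. By Theorem~\ref{thm:LS} and the contraction principle, $\E\,\cS(W)\gtrsim r\log^{3/4}m$. By concentration, $\cS(W)\gtrsim r\log^{3/4}m$ except with probability $\exp(-c\log^{3/2}m)$. By independence, $\max_p\|W_p\|\gtrsim r\log^{1/2}m$ except with probability $e^{-m}$. By Markov's inequality, $\sum_p\|\zeta_p\|\le r$ except with probability $O(m^2r)$. These probabilities are summable in $j$. Hence, almost surely, for all large $j$,
\begin{equation}\label{eq:low}
\cS(X)\ge c\,\omega_*(r)\;,\qquad\max_p\|X_p\|\ge c\,\theta_*(r^2)\;.
\end{equation}
These events are invariant under simultaneous conjugation of the lassos. By (c) and Definition~\ref{def:YM}, \eqref{eq:low} therefore also holds for the lassos of $\hol B$.

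By \eqref{eq:young}, the holonomy of $B$ around $p$ is $1+B(\partial p)+O(r^{2\beta})$, and the tail of the lasso has holonomy $1+O(mr^\beta)$. The constants here are random but do not depend on $j$. So $X_p=B(\partial p)+O(mr^{2\beta})$. The sum of $B(\partial p)$ over $p\in S$ is a signed sum of $B$ over the edges in $\partial S$. Since $m^3r^{2\beta}=o(r)$, we obtain
\[
\cS(X)\le\sup_{|x-y|\le r}\|B(x,y)\|+o(r)\;,\qquad\max_p\|X_p\|\le2\sup_{|T|\le r^2}\|B(\partial T)\|+o(r)\;.
\]
Together with \eqref{eq:low}, this proves the two lower bounds along dyadic scales. The general case follows by monotonicity.

Finally, let $\Sigma=\Lambda$, and fix a small $\delta>0$. For large $R$ choose $r$ with $R\,\omega_*(r)=\delta$, and fix an equilateral triangle $T$ of side $r$. If $|B|_*\le R$, then \eqref{eq:mod} and \eqref{eq:young} give $\|\hol B(\partial T)-1\|\le C\delta$. For small $\delta$, the heat kernel lower bound $q_s\ge ce^{-C/s}$ shows that this inequality fails with probability at least $ce^{-C/r^2}$. Hence
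\[
\P(|B|_*>R)\ge c\exp(-CR^2\log^{3/2}R)\;,
\]
which proves the last assertion.
\end{proof}

\end{document}
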